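\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,geometry}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\setminus}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\fin}{\hspace*{\fill}$\Box$}

\begin{document}

\title[Spectral edges of periodic graph operators]{Spectral edges and band crossings of periodic graph operators}
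\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider Schr\"odinger operators with fixed edge weights on an arbitrary connected $\bZ^d$-periodic graph, $d\ge 2$. We prove the spectral edges conjecture for every lattice of periods without short vectors; some restriction on the lattice is known to be necessary. For such a lattice and a generic potential, the band functions are moreover Morse functions away from their crossings, and the crossings are transversal.
\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}

The spectrum of a periodic Schr\"odinger operator is the union of the ranges of its band functions, and its boundary points are called \emph{spectral edges}. The notion of effective mass, and most results on the behaviour of the operator near an edge, assume that the edge is \emph{regular}: it is attained by a single band function, at isolated points, and with non-degenerate Hessian. The \emph{spectral edges conjecture} asserts that all edges are regular when the potential is generic, see \cite{No}, \cite{CdV3}, \cite[Conjecture 5.25]{Ku}.

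For operators on $\bR^d$, Kirsch and Simon \cite{KS} proved that the bottom of the spectrum is regular, and Klopp and Ralston \cite{KR} that an edge is generically attained by a single band. For $d=2$, Filonov and Kachkovskiy \cite{FK1} showed that the extrema are isolated, and Parnovski and Shterenberg \cite{PS} that they can be made non-degenerate by a small perturbation with a larger period.

On a graph, the potentials with a given lattice of periods form a finite-dimensional space, and the conjecture may fail: the checkerboard potentials on $\bZ^2$ have edges attained along curves \cite{FK1}. On $\bZ^d$, for wide classes of lattices, Liu \cite{Li} and Filonov and Kachkovskiy \cite{FK2} proved that the set where an edge is attained has dimension at most $d-2$. Do, Kuchment and Sottile \cite{DKS} showed that in an algebraic family of graph operators degenerate critical points occur either for almost all parameters or for almost none. They, and then Faust and Sottile \cite{FS1, FS2}, obtained generic non-degeneracy for particular graphs and families of graphs. We treat here all periodic graphs, and only the potential is allowed to vary.

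By a \emph{periodic graph} we mean a connected, locally finite, simple graph $G$, with vertex set $X$, on which $\bZ^d$ acts by automorphisms, freely on $X$ and with finitely many orbits. Let $\Gamma\subset\bZ^d$ be a subgroup of finite index, and let $\sys\Gamma$ be the length of its shortest non-zero vector. We fix $\Gamma$-periodic real \emph{weights} $a_{xy}=a_{yx}$, which are non-zero exactly when $x$ and $y$ are adjacent. For $V\in\bR^{X/\Gamma}$ we set:
\[
H=A+V,\qquad (Af)(x)=\sum_{y}a_{xy}f(y).
\]
The band functions $\lambda_1(k)\le\cdots\le\lambda_n(k)$, where $n=|X/\Gamma|$ and $k\in(\bR/2\pi\bZ)^d$, are the eigenvalues of the Hermitian Floquet matrix $H(e^{ik})$, see \S\ref{s:critical}. Our main result is:

\begin{theorem}\label{t:main}
Let $G$ be a periodic graph with $d\ge2$. There is $L=L(G)$ such that, for any $\Gamma$ with $\sys\Gamma\ge L$ and any $\Gamma$-periodic weights, the following holds for all $V$ outside a proper algebraic subset of $\bR^{X/\Gamma}$:
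\begin{enumerate}
\item[(a)] Each $\lambda_j$ is a Morse function on the open set where it is a simple eigenvalue.
\item[(b)] If $k$ and $\tilde k$ are critical points of $\lambda_j$ and $\lambda_l$ in these open sets and $\lambda_j(k)=\lambda_l(\tilde k)$, then $\tilde k=\pm k$ and $j=l$.
\item[(c)] If $H(e^{ik})$ has a multiple eigenvalue, then the Hermitian operators on its eigenspace are spanned by the identity and the compressions of $\partial H/\partial k_1,\ldots,\partial H/\partial k_d$.
\end{enumerate}
In particular, every spectral edge is regular and is attained at a single pair $\pm k$.
\end{theorem}

The hypothesis on $\Gamma$ cannot be replaced by a lower bound on its index, see Example \ref{e:index}. We do not determine the best $L$, and we do not decide the conjecture for lattices with short vectors. For instance, on the graph $\bZ^d$ with periods $q_1,\ldots,q_d$, the theorem covers the case where all $q_i$ exceed a constant depending on $d$.

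The proof starts from the observation that a degeneracy which persists for generic $V$ imposes one quadratic relation on the Bloch eigenfunctions at each vertex (Lemma \ref{l:sard}). The quasimomenta and the energy involved use up at most $2d+1$ of the $n$ parameters $V(x)$. We send the remaining parameters to infinity along suitable curves and examine the leading term of a Schur complement. This shows that its jets can be varied freely (Theorem \ref{t:jets}), which contradicts the relations. The use of transversality for eigenvalues, and the imitation of a weighted graph by a degenerating operator, go back to Colin de Verdi\`ere \cite{CdV1, CdV2, CdV3}.

In \S\ref{ss:cons} we deduce that generically there are no band crossings for $d=2$, and only conical ones for $d=3$. We also get a counterpart of the theorem of \cite{PS} for all graphs and all $d\ge2$, in which the period is enlarged by a factor depending only on the graph. In \S\ref{s:families} we show that, in the absence of flat bands, the potentials for which a simple band has non-isolated critical points form a set whose codimension tends to infinity with $\sys\Gamma$.

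\section{Critical points of band functions}\label{s:critical}

We first fix the notations. By Hermite's reduction theorem, $\Gamma$ has a basis the product of whose lengths is at most a constant $c_d$ times the index of $\Gamma$. We fix such a basis. By Cramer's rule, the linear map which sends it to the standard basis of $\bR^d$ has norm at most $c'_d/\sys\Gamma$. The basis defines the monomials $z^\gamma$ and the products $\xi\cdot\gamma$, for $\gamma\in\Gamma$, $z\in(\bC^*)^d$ and $\xi\in\bC^d$. We write $\partial_j=z_j\,\partial/\partial z_j$ and $\partial_\xi=\sum\xi_j\partial_j$.

Let $D\subset X$ be a set of representatives of $X/\Gamma$; we identify the two sets. For $W\in\bC^D$, the \emph{Floquet matrix} of $A+W$ is:
\[
H_W(z)_{xy}=\sum_{\gamma\in\Gamma}a_{x,y+\gamma}z^\gamma+W(x)\delta_{xy},\qquad x,y\in D.
\]
It satisfies $H_W(z)\tp=H_W(z^{-1})$, and another choice of $D$ conjugates it by a diagonal matrix of monomials. We write $H(z)$ for $H_V(z)$. The spectrum of $H$ on $\ell^2(X)$ is the union of the spectra of the matrices $H(e^{ik})$, see \cite{Ku}. If $f:X\to\bC$ is supported in $D$, then:
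\begin{equation}\label{eq:periodize}
(H_W(z)f)(x)=\sum_{\gamma\in\Gamma}z^\gamma\,((A+W)f)(x-\gamma),\qquad x\in D.
\end{equation}

\subsection{Generic potentials}
Let $\bF\subset\bR$ be the countable field generated by the weights.

\begin{definition}\label{d:generic}
A potential $V$ is \emph{$s$-generic} if at least $n-s$ of its $n$ values are algebraically independent over $\bF$. It is \emph{generic} if it is $0$-generic.
\end{definition}

\begin{remark}\label{r:generic}
We shall use three standard facts.

(1) A semi-algebraic subset of $\bR^n$ of codimension at most $s$ contains an $s$-generic point, since its projection to some $n-s$ coordinates has non-empty interior. Hence a semi-algebraic set without generic points lies in a proper algebraic subset.

(2) Let $V$ be $s$-generic, let $\bF'\subset\bC$ be an extension of $\bF$ of transcendence degree at most $t$, and let $\lambda\in\bF'$. Then there is $S\subset X/\Gamma$ with $|S|\le s+t$ such that the numbers $V(x)-\lambda$, $x\notin S$, are algebraically independent over $\bF'$.

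(3) The partial derivatives with respect to finitely many algebraically independent numbers over $\bF$ extend to derivations of the field $\bC$ which vanish on $\bF$. For generic $V$ we fix such an extension $\delta_x$ of $\partial/\partial V(x)$, for each $x\in X/\Gamma$.
\end{remark}

The next lemma is an easy case of the generic absence of flat bands, proved by Faust and Kachkovskiy \cite{FaK}.

\begin{lemma}\label{l:compact}
If $V$ is generic and $\lambda\in\bC$, then $Hf=\lambda f$ has no non-zero solution supported in a set of representatives $D$.
\end{lemma}

\begin{proof}
Let $C$ be the support of such a solution, and normalise one value of $f$ to $1$. Since $G$ is infinite and connected, some $y\notin C$ is adjacent to $C$. The equation at $y$ is a non-trivial linear relation $\sum_{x\in C}a_{yx}f(x)=0$, so the values of $f$ generate a field of transcendence degree at most $|C|-2$ over $\bF$. But $V(x)=\lambda-(Af)(x)/f(x)$ for $x\in C$, so these $|C|$ values of $V$ are algebraically dependent, a contradiction.
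\end{proof}

\subsection{The density at a critical point}
Let $\lambda$ be a simple root of $\chi=\det(H(z)-\lambda)$. It extends to a holomorphic eigenvalue $\mu$, defined near $(z,V)$. Let $\psi$ and $\phi$ be holomorphic eigenvectors for $\mu$ of the Floquet matrix and of its transpose, with $\phi\tp\psi=1$. The \emph{density} at $x\in D$ is the function:
\[
\rho_x:=\frac{\partial\mu}{\partial V(x)}=\phi(x)\psi(x).
\]
Every partial derivative $g$ of $\mu$ is a rational function of $(z,V,\mu)$ over $\bF$, whose denominator is a monomial in $z$ times a power of $\partial\chi/\partial\lambda$. A derivation $\delta$ of $\bC$ over $\bF$, applied to $\chi=0$, gives the same formula for $\delta\lambda$ as implicit differentiation does. Therefore the value of $g$ at $(z,V)$ obeys the chain rule:
\begin{equation}\label{eq:chain}
\delta\big(g(z,V)\big)=\sum_{j}\partial_jg\;\frac{\delta z_j}{z_j}+\sum_{y}\frac{\partial g}{\partial V(y)}\;\delta V(y).
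\end{equation}
We say that $(z,\lambda)$ is a \emph{simple critical point} if $\partial_j\mu(z,V)=0$ for all $j$. We write $z^2=1$ when all coordinates of $z$ are $\pm1$.

\begin{lemma}\label{l:sard}
Let $V$ be generic, let $(z,\lambda)$ be a simple critical point, and let $\xi$ be in the kernel of the Hessian $(\partial_i\partial_j\mu)$ at this point. Then, for all $x\in D$, we have at $(z,V)$:
\begin{enumerate}
\item[(a)] $\rho_x=\delta_x\lambda$,
\item[(b)] $\partial_\xi\rho_x=0$,
\item[(c)] $\partial_\xi^2\rho_x=0$, provided that $z^2=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is \eqref{eq:chain} for $g=\mu$. For (b), apply $\delta_x$ to the equalities $\partial_j\mu=0$, multiply by $\xi_j$ and sum; the terms containing $\delta_xz_i$ cancel since $\xi$ is in the kernel. For (c), apply $\delta_x$ to $\sum\xi_i\xi_j\,\partial_i\partial_j\mu=0$. Here $\delta_xz=0$, and the terms containing $\delta_x\xi_i$ cancel for the same reason.
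\end{proof}

\section{Schur complements of operators with long periods}\label{s:schur}

We prove that the relations of Lemma \ref{l:sard} are too many to hold together. We first introduce the necessary notions and state the result; its proof takes the rest of the section. From now on $d\ge2$.

\subsection{The Schur complement and its jets}
Let $S\subset D$ and $U=D\m S$. Assume that the block $H_W(z)_{UU}$ is invertible, which is the case if the $W(x)$, $x\in U$, are algebraically independent over $\bF(z)$. Each $u\in\bC^S$ has a unique extension $E(z)u\in\bC^D$ such that $H_W(z)E(z)u$ vanishes on $U$. The \emph{Schur complement} onto $S$ is:
\[
T(z)=H_W(z)_{SS}-H_W(z)_{SU}\,H_W(z)_{UU}^{-1}\,H_W(z)_{US}.
\]
Thus $T(z)u$ is the restriction of $H_W(z)E(z)u$ to $S$, and $T(z)\tp=T(z^{-1})$. If $E_x$ denotes the row of $E$ at $x\in U$, then differentiation gives:
\begin{equation}\label{eq:dT}
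\frac{\partial T}{\partial W(x)}(z)=E_x(z^{-1})\tp E_x(z).
\end{equation}

For a subspace $\cK\subset\bC^S$, let $\cM(\cK)$ be the space of $S\times S$ matrices $M$ of Laurent polynomials in $z$ such that $M(z)\tp=M(z^{-1})$ and $M(z)\cK=0$ for all $z$.

\begin{theorem}\label{t:jets}
For each integer $r\ge1$ there is $L(G,r)$ with the following property. Let $\sys\Gamma\ge L(G,r)$, and let $S\subset X/\Gamma$ with $|S|\le r$. One can choose $D$ so that, for any set $Z=Z^{-1}\subset(\bC^*)^d$ with $|Z|\le4$, and any $W$ whose values outside $S$ are algebraically independent over $\bF(Z)$, there is a subspace $\cK\subset\bC^S$ such that:
\begin{enumerate}
\item[(a)] Each element of $\cK$ extends to a function $f$ supported in $D$ with $(A+W)f=0$ on $X\m S$.
\item[(b)] If a linear form $\Lambda$ on the $r$-jets at $Z$ of $S\times S$ matrix functions vanishes on $\partial T/\partial W(x)$ for all $x\notin S$, then it vanishes on $\cM(\cK)$.
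\end{enumerate}
\end{theorem}

\begin{remark}\label{r:K}
If $f$ is as in (a), then \eqref{eq:periodize} shows that $H_W(z)f$ is the restriction of $(A+W)f$ to $D$, for any $z$. Consequently, if $z\in Z$, $H_W(z)\psi=0$ and $\psi_S\in\cK$, then $\psi=E(z)\psi_S=f$ on $D$, and $(A+W)f=0$ on all of $X$. So if $A+W$ kills no non-zero function supported in $D$, then the kernels of $H_W(z)$ and of $H_W(z)\tp=H_W(z^{-1})$ both inject into $\bC^S/\cK$.
\end{remark}

\subsection{A universal network}
By a \emph{network} we mean a $\bZ^d$-periodic, locally finite graph embedded in $\bR^d$ with polygonal edges. We let it carry arbitrary periodic complex weights on its edges and vertices, zero being allowed, and we form its Floquet matrix as above. The two local moves in the next proof are the subdivision and crossing gadgets of Oliveira and Terhal \cite{OT}, in the form suited to Schur complements.

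\begin{lemma}\label{l:network}
Let $Q=[-h,h]^d$ with $0<h<1/2$, let $q_1,\ldots,q_m$ be distinct points of $\partial Q$, and let $\Delta\subset\bZ^d$ be finite. There is a network $N$ such that:
\begin{enumerate}
\item[(a)] $N$ meets $Q+\bZ^d$ only at the points $q_i+\gamma$, called terminals. These are vertices of degree one, and no two of them are adjacent.
\item[(b)] Every $m\times m$ Laurent matrix $M$ with exponents in $\Delta$ and with $M(z)\tp=M(z^{-1})$ is the Schur complement onto $\{q_1,\ldots,q_m\}$ of the Floquet matrix of $N$, for suitable weights. The eliminated block is invertible for all $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw short disjoint paths $q_i,u_i',u_i$ going out of $Q$. Join $u_i$ to $u_j+\gamma$ by an arc, for all $i,j$ and $\gamma\in\Delta$ with $(j,\gamma)\ne(i,0)$, and extend periodically. This can be done away from the cubes and the short paths, whose complement is connected since $d\ge2$. Give the weight $1$ to the edges of the short paths and the weight $0$ to $q_i$ and $u_i'$. The remaining weights can be chosen so that the Floquet matrix is:
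\[
\begin{pmatrix}0&I&0\\ I&0&I\\ 0&I&M(z)\end{pmatrix}.
\]
Its Schur complement onto the first block is $M(z)$, and the eliminated block has determinant $\pm1$.

If $d\ge3$, general position makes the arcs disjoint except at their ends, and we are done. If $d=2$, it leaves finitely many transversal double crossings modulo $\bZ^2$. We remove them by two moves, performed periodically.

An edge of weight $c$ may be subdivided by a new vertex of weight $-1$, the two halves having the weights $1$ and $c$. Eliminating the new vertex restores the edge and adds $1$ and $c^2$ to the weights of its ends, which we compensate. We may thus assume that each crossing is formed by two edges $v_1v_3$ and $v_2v_4$, of weights $c$ and $c'$, in a small disk. Replace them by a wheel. Its centre has the weight $-1$, its spokes have the weights $(b_1,b_2,b_3,b_4)=(1,1,c,c')$, and the rim edge $v_iv_{i+1}$ has the weight $-b_ib_{i+1}$. We also subtract $b_i^2$ from the weight of $v_i$. Eliminating the centre adds the matrix $(b_ib_j)$, which cancels the rim and restores the two edges.
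\end{proof}

\subsection{Drawing the network in the graph}\label{ss:draw}
We fix the following data, which depend only on $d$ and $r$. Let $\frac12-\frac1{2r}=h_0<h_1<h<\frac12$, and let $Q_0\subset Q_1\subset Q$ be the cubes centred at $0$ with these half-sides. Choose $r+1$ disjoint closed intervals $I_0,\ldots,I_r\subset\,]h_0,h_1[$ of positive length. The \emph{slabs} are the $2d(r+1)$ sets:
\[
\Sigma=\{t\in Q\mid \pm t_j\in I_i\}.
\]
Slabs with the same $j$ and the same sign are called \emph{parallel}. Since $d\ge2$, we may choose distinct points $q_\Sigma\in\partial Q$ with $q_\Sigma\notin\overline{Q\m\Sigma}$. Let $N$ be given by Lemma \ref{l:network} for these points and for $\Delta=\{\gamma\mid\max_j|\gamma_j|\le4r+3\}$.

For each non-terminal vertex $u$ of $N$, let $K_u$ be the union of $u$ and of short closed initial segments of the edges at $u$. For a terminal $u$, let $K_u$ be the translate of $Q$ containing it. For each edge $e=uv$, let $J_e$ be the closure of $e\m(K_u\cup K_v)$. We make these choices periodically, so that distinct sets $K_u$ are disjoint, distinct arcs $J_e$ are disjoint, and $J_e$ meets only the two sets $K_u$ and $K_v$.

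We now transfer this picture to $G$. Fix a $\bZ^d$-equivariant map $p:X\to\bZ^d$ and a finite connected set of vertices $Y\supset p^{-1}(\{-1,0,1\}^d)$. Let $\alpha$ be an affine map whose linear part sends our basis of $\Gamma$ to the standard basis, and let $\pi=\alpha\circ p$. Among $r$ points of $\bR/\bZ$ there is a gap of length at least $1/r$. We may therefore choose the translation part of $\alpha$ so that each element of $S$ has a representative in $\pi^{-1}(Q_0)$, and we identify $S$ with these representatives. For a compact connected set $K\subset\bR^d$ we put:
\[
\widehat K=\bigcup\{\,Y+\nu\mid \nu\in\bZ^d,\ \alpha(\nu+[0,1]^d)\cap K\ne\emptyset\,\}.
\]
This is a finite connected set of vertices containing $\pi^{-1}(K)$. The operation $K\mapsto\widehat K$ commutes with unions and with the action of $\Gamma$. There is a constant $c_G$ such that, for $\eta=c_G/\sys\Gamma$, the set $\pi(\widehat K)$ lies within distance $\eta$ of $K$, and adjacent vertices have images at distance at most $\eta$.

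We choose $L(G,r)$ so large that $\eta$ is smaller than $h-h_1$ and than the lengths of the $I_i$, and that:

\smallskip\noindent
$(*)$ \emph{if $K$ and $K'$ are disjoint and are translates by $\bZ^d$ of sets among $Q_0$, $\Sigma$, $\overline{Q\m\Sigma}$, $K_u$, $J_e$, then $\widehat K$ and $\widehat{K'}$ are at distance at least $4$ in $G$.}

\smallskip\noindent
This is possible since there are only finitely many such compact sets modulo $\bZ^d$.

Orient the edges of $N$ periodically, so that terminals are initial points. For an edge $e$ from $u$ to $v$, choose, again periodically, a shortest path $y_1,\ldots,y_l$ inside $\widehat J_e$ from the vertices at distance $\le1$ from $\widehat K_u$ to those at distance $\le1$ from $\widehat K_v$. By $(*)$ we have $l\ge3$. By minimality, the path is induced, it avoids $\widehat K_u\cup\widehat K_v$, only $y_1$ is adjacent to $\widehat K_u$, and only $y_l$ is adjacent to $\widehat K_v$. We call $y_2$ the \emph{connector} of $e$. We add $y_1$ to $\widehat K_u$, and $y_3,\ldots,y_l$ to $\widehat K_v$.

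The connected sets obtained from the $\widehat K_u$ after all these additions will be called \emph{cells}. By $(*)$ and by construction:
\begin{itemize}
\item distinct cells are disjoint and non-adjacent;
\item the connector of $e$ lies in no cell, and its only neighbours in the cells are $y_1$ and $y_3$.
\end{itemize}
Let $\Omega=\widehat Q$. The cell containing $\Omega$ is $B=\Omega\cup\Pi$, where $\Pi$ consists of the vertices $y_1$ of the edges starting at the points $q_\Sigma$. We call these vertices \emph{ports} and denote them by $\tau_\Sigma$.

The arc $J_e$ starting at $q_\Sigma$ is disjoint from $\overline{Q\m\Sigma}$, so $\tau_\Sigma$ is adjacent to $\widehat\Sigma$. For $r+1$ parallel slabs, the sets $\widehat\Sigma\cup\{\tau_\Sigma\}$ are therefore connected subsets of $B\m S$, and by $(*)$ they are pairwise disjoint and non-adjacent.

Finally, we choose $D$ to contain $B$ and one cell from each other $\Gamma$-orbit of cells. On the union of the cells contained in $D$, the Floquet matrix is block diagonal and does not depend on $z$.

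\subsection{Solutions which vanish at the ports}
Let $W$ be as in Theorem \ref{t:jets}. All principal minors of $A+W$ on $B\m S$ are non-zero. Each $u\in\bC^S$ thus extends uniquely to a function $f_u$ supported in $B$ with $(A+W)f_u=0$ on $B\m S$. We define:
\[
P:\bC^S\to\bC^\Pi,\qquad Pu=f_u|_\Pi,\qquad \cK:=\ker P.
\]

\begin{lemma}\label{l:ports}
If $u\in\cK$, then the support of $f_u$ and all its neighbours lie in $\Omega$.
\end{lemma}

\begin{proof}
Since $\eta<h-h_1$, it is enough to show that the support of $f=f_u$ lies in $\pi^{-1}(Q_1)$. Suppose that it does not. Every connected component of the support meets $S$, since otherwise a principal minor on $B\m S$ would vanish. So there is a path in the support from $S\subset\pi^{-1}(Q_0)$ to the complement of $\pi^{-1}(Q_1)$. Up to its first exit this path stays in $\pi^{-1}(Q)$, and its steps are shorter than the widths of the slabs. Hence there are $r+1$ parallel slabs $\Sigma$ and vertices $x_\Sigma\in\widehat\Sigma$ with $f(x_\Sigma)\ne0$.

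Let $R$ be the inverse of the restriction of $A+W$ to $B\m S$, and let $x$ be one of the $x_\Sigma$. Extend $\partial/\partial W(x)$ from $\bF(W|_{B\m S})$ to a derivation $\delta$ of $\bC$, and apply it to the equations defining $f$. We get $\delta f=f_{\delta u}-f(x)R(\cdot,x)$ on $B\m S$. Since $f$ vanishes on $\Pi$, the restriction of $R(\cdot,x)$ to $\Pi$ lies in the image of $P$. This image has dimension at most $r$, and therefore:
\begin{equation}\label{eq:minor}
\det\big(R(\tau_\Sigma,x_{\Sigma'})\big)_{\Sigma,\Sigma'}=0,
\end{equation}
where $\Sigma$ and $\Sigma'$ run over our $r+1$ slabs. By algebraic independence, \eqref{eq:minor} is an identity of rational functions of $W|_{B\m S}$.

Choose an induced path from $x_\Sigma$ to $\tau_\Sigma$ in $\widehat\Sigma\cup\{\tau_\Sigma\}$, for each $\Sigma$, and let $W$ tend to infinity at all other vertices. These paths are disjoint and non-adjacent, so the matrix in \eqref{eq:minor} tends to a diagonal one. Each diagonal entry is a corner entry of the inverse of a tridiagonal matrix. Up to sign, it is the product of the weights along the path divided by a determinant, so it is non-zero. This contradicts \eqref{eq:minor}.
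\end{proof}

The lemma proves Theorem \ref{t:jets}(a). It also shows that, for $u\in\cK$, the function $(A+W)f_u$ does not change when we modify $W$ on $D\m\Omega$. By \eqref{eq:periodize}, it follows that:
\begin{equation}\label{eq:fixed}
T(z)u\ \text{ depends neither on $z$ nor on $W|_{D\m\Omega}$, for $u\in\cK$.}
\end{equation}

\subsection{Potentials tending to infinity}
Let $T_0$ be the Schur complement onto $S$ of the restriction of $A+W$ to $B$. It is a constant matrix.

\begin{lemma}\label{l:limit}
Let $M\in\cM(\cK)$ have its exponents in $\Delta$. There is a family of complex potentials $W_\e$, equal to $W$ on $\Omega$, whose Schur complements satisfy
\[
T_\e(z)=T_0+\e M(z)+O(\e^2)\quad\text{as }\e\to0,
\]
uniformly on compact subsets of $(\bC^*)^d$.
\end{lemma}

\begin{proof}
The matrix $M(z)$ kills $\cK=\ker P$ on both sides. Hence $M=P\tp\tilde MP$, where $\tilde M$ has exponents in $\Delta$ and $\tilde M(z)\tp=\tilde M(z^{-1})$.

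We first tune each cell $C\ne B$ contained in $D$. For a nowhere zero vector $v$ on $C$, put $W_0(x)=-\sum_{y\in C}a_{xy}v(y)/v(x)$. The restriction of $A+W_0$ to $C$ kills $v$, and it is congruent to minus the Laplacian with conductances $a_{xy}v(x)v(y)$. By the matrix-tree theorem, its kernel is one-dimensional if the sum, over the spanning trees of $C$, of the products of their conductances is non-zero. Number the vertices of $C$ and take $v(x_i)=t^{2^i}$. The conductances then have distinct degrees in $t$, so a single spanning tree has the maximal degree, and the sum is non-zero for large $t$. We fix such a vector $v=v_C$. On $B$ we put $W_0=W$.

We define $W_\e$ in terms of complex parameters $c_e$ and $w_x$, one for each orbit of edges and of vertices of $N$:
\begin{itemize}
\item On the cells, $W_\e=W_0$, except that we add $\e w_x$ at each port $x$ and at one chosen vertex $x$ of each cell $C\ne B$.
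\item At the connector of $e$ we put $W_\e=-1/(\e c_e)$, if $c_e\ne0$.
\item At all the remaining vertices we put $W_\e=\e^{-2}$.
\end{itemize}
We compute $T_\e$ by three successive eliminations.

First we eliminate the vertices outside the cells. Their block is a large diagonal matrix plus a bounded one, so its inverse is diagonal up to $O(\e^2)$. The result is $F_0+\e F_1(z)+O(\e^2)$. Here $F_0$ is the constant, symmetric, block diagonal matrix given by $A+W_0$ on the cells, and $F_1$ is the Floquet matrix of the periodic quadratic form:
\begin{equation}\label{eq:form}
\sum_e c_e\big(a_{y_2y_1}f(y_1)+a_{y_2y_3}f(y_3)\big)^2+\sum_x w_xf(x)^2,
\end{equation}
where $y_1,y_2,y_3$ refer to the path of $e$.

Next we decompose the functions on the cells in $D$ as $\mathcal E_0\oplus\mathcal E_1\oplus\mathcal E_2$. The space $\mathcal E_0\cong\bC^S$ consists of the $f_u$, and $\mathcal E_1$ is spanned by the $v_C$. The space $\mathcal E_2$ is the sum of $\bC^{B\m S}$ and of a complement of $v_C$ in each $\bC^C$. The three summands are orthogonal for the bilinear form $F_0$, which equals $T_0$ on $\mathcal E_0$, vanishes on $\mathcal E_1$ and is non-degenerate on $\mathcal E_2$. Since $\mathcal E_1\oplus\mathcal E_2$ is the space of functions vanishing on $S$, we may compute $T_\e$ by eliminating $\mathcal E_2$ and then $\mathcal E_1$. The first of these steps leaves:
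\[
(T_0\oplus0)+\e\,F_1(z)|_{\mathcal E_0\oplus\mathcal E_1}+O(\e^2).
\]

On $\mathcal E_0\oplus\mathcal E_1$, the form \eqref{eq:form} depends only on the values $Pu$ at the ports and on the coefficients of the $v_C$. In these variables it is the form of a weighted copy of $N$. The weight of an edge $e$ is $c_e$ times a non-zero constant. The weight of a vertex is the corresponding $w_x$ times a non-zero constant, plus a linear function of the $c_e$. We can therefore obtain any weights on $N$, and we take those given by Lemma \ref{l:network} for $\tilde M$. Eliminating $\mathcal E_1$ now yields $T_\e=T_0+\e P\tp\tilde MP+O(\e^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:jets}(b)]
Let $\Theta$ be the space of constant matrices which kill $\cK$ on both sides. Let $\cJ$ be the space of $r$-jets at $Z$ of those holomorphic germs $M$ with values in $\Theta$ which satisfy $M(z)\tp=M(z^{-1})$. Each coordinate takes at most four values on $Z$. By Hermite interpolation, any element of $\cJ$ is the jet of a $\Theta$-valued polynomial $M$ of degree at most $4(r+1)-1$ in each variable. Replacing $M(z)$ by $\frac12(M(z)+M(z^{-1})\tp)$, we see that $\cJ$ is exactly the space of jets of the elements of $\cM(\cK)$ with exponents in $\Delta$.

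Keep $W|_\Omega$ fixed, and let $\Phi$ be the rational map which sends a potential on $D\m\Omega$ to the $r$-jet at $Z$ of $T-T_0$. For $u\in\cK$, the vectors $T(z)u$ and $T_0u$ both equal the restriction of $(A+W)f_u$ to $S$, see \eqref{eq:fixed}. So $\Phi$ takes its values in $\cJ$.

We claim that its image is Zariski dense. Suppose that a non-zero polynomial on $\cJ$ vanishes on the image. By Lemma \ref{l:limit} and Cauchy's estimates, for any $J\in\cJ$ it vanishes along a curve $\e J+O(\e^2)$. Its lowest homogeneous part then vanishes on all of $\cJ$, a contradiction.

Hence the differential of $\Phi$ has generic rank $\dim\cJ$. Its entries are rational functions of $W|_{D\m\Omega}$ with coefficients in $\bF(Z,W|_{\Omega\m S})$, and the given values of $W$ on $D\m\Omega$ are algebraically independent over this field. So the rank at the given $W$ is $\dim\cJ$. In other words, the jets of the matrices $\partial T/\partial W(x)$, $x\in D\m\Omega$, span $\cJ$. This proves (b).
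\end{proof}

\section{Proof of Theorem \ref{t:main}, some consequences and examples}\label{s:proof}

We take $r=2d+1$ and $L=L(G,r)$. The set of potentials for which one of (a), (b), (c) fails is semi-algebraic, by the Tarski--Seidenberg theorem. By Remark \ref{r:generic}(1), it is enough to prove these statements for a generic $V$.

In each case we shall be given a value $\lambda$ and one or two points $z,\tilde z$. We let $Z$ consist of these points and their inverses, and we put $W=V-\lambda$. The field $\bF(Z,\lambda)$ has transcendence degree at most $2d+1$ over $\bF$. We choose $S$ by Remark \ref{r:generic}(2), and then $D$ and $\cK$ by Theorem \ref{t:jets}. Lemma \ref{l:compact} and Remark \ref{r:K} show that the right and left eigenspaces of $H(z)$ for $\lambda$ inject into $\bC^S/\cK$, and likewise at $\tilde z$.

In particular, given a right eigenvector $\psi$ and a left eigenvector $\phi$, there is a linear form on $\bC^S$ which vanishes on $\cK$ but neither at $\psi_S$ nor at $\phi_S$. Its square is a constant symmetric matrix $M_0$ such that:
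\begin{equation}\label{eq:M0}
M_0\in\cM(\cK),\qquad \phi_S\tp M_0\psi_S\ne0.
\end{equation}

\subsection{Proof of Theorem \ref{t:main}(a).}
Let $(z,\lambda)$ be a simple critical point, and suppose that $\xi\ne0$ is in the kernel of the Hessian. Put $z(t)=(z_1e^{t\xi_1},\ldots,z_de^{t\xi_d})$, and let $\psi(t)$, $\phi(t)$ be the normalised holomorphic eigenvectors along this curve. Since $\mu(z(t),V)=\lambda+O(t^3)$, we have $H_W(z(t))\psi(t)=O(t^3)$. Hence:
\[
\psi(t)=E(z(t))\psi_S(t)+O(t^3),\qquad \phi(t)=E(z(t)^{-1})\phi_S(t)+O(t^3).
\]
By \eqref{eq:dT} we get, for $x\notin S$:
\begin{equation}\label{eq:rho}
\rho_x(z(t))=\phi_S(t)\tp\,\frac{\partial T}{\partial W(x)}(z(t))\,\psi_S(t)+O(t^3).
\end{equation}
Let $\nu=1$ if $z^2\ne1$ and $\nu=2$ if $z^2=1$, and define:
\[
\Lambda(M)=\frac{d^\nu}{dt^\nu}\Big|_{t=0}\phi_S(t)\tp M(z(t))\,\psi_S(t).
\]
By \eqref{eq:rho} and Lemma \ref{l:sard}(b),(c), the form $\Lambda$ vanishes on all the $\partial T/\partial W(x)$, $x\notin S$. By Theorem \ref{t:jets}, it vanishes on $\cM(\cK)$.

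Choose $\gamma\in\Gamma$ with $\xi\cdot\gamma\ne0$ and, in case $\nu=1$, also with $z^{2\gamma}\ne1$. This is possible since a group is not the union of two proper subgroups. The Laurent polynomial
\begin{equation}\label{eq:g}
g(\zeta)=\zeta^\gamma+\zeta^{-\gamma}-z^\gamma-z^{-\gamma}
\end{equation}
satisfies $g(\zeta^{-1})=g(\zeta)$, and we have:
\[
g(z(t))=(z^\gamma-z^{-\gamma})(\xi\cdot\gamma)\,t+\tfrac12(z^\gamma+z^{-\gamma})(\xi\cdot\gamma)^2t^2+O(t^3).
\]
So $g(z(t))$ vanishes to order exactly $\nu$. With $M_0$ as in \eqref{eq:M0}, we get $gM_0\in\cM(\cK)$ and $\Lambda(gM_0)\ne0$, a contradiction. \fin

\subsection{Proof of Theorem \ref{t:main}(b).}
Let $(z,\lambda)$ and $(\tilde z,\lambda)$ be simple critical points, with normalised eigenvectors $\psi,\phi$ and $\tilde\psi,\tilde\phi$. By Lemma \ref{l:sard}(a), their densities at $x$ both equal $\delta_x\lambda$. By \eqref{eq:dT}, the form
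\[
\Lambda(M)=\phi_S\tp M(z)\psi_S-\tilde\phi_S\tp M(\tilde z)\tilde\psi_S
\]
vanishes on all the $\partial T/\partial W(x)$, $x\notin S$, and hence on $\cM(\cK)$. If $\tilde z\ne z^{\pm1}$, then there is a Laurent polynomial $g$ with $g(\zeta^{-1})=g(\zeta)$, $g(z)=1$ and $g(\tilde z)=0$. This gives $\Lambda(gM_0)\ne0$, a contradiction. So $\tilde z=z^{\pm1}$. The matrices $H(z)$ and $H(z^{-1})=H(z)\tp$ have the same eigenvalues and $\lambda$ is simple, so the two band indices agree. \fin

\subsection{Proof of Theorem \ref{t:main}(c).}
Let $\lambda$ be an eigenvalue of multiplicity $m\ge2$ of $H(z)$, where $z=e^{ik}$. We have $z^2\ne1$. Indeed, for $z^2=1$ the discriminant of the characteristic polynomial of $H(z)$ is a polynomial in $V$ over $\bF$. Its top homogeneous part is $\prod(V(x)-V(y))^2$, the product being over pairs of vertices of $D$, so it does not vanish at a generic $V$.

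Let $\psi^1,\ldots,\psi^m$ be an orthonormal basis of the eigenspace. The vectors $\phi^b=\overline{\psi^b}$ are left eigenvectors. If (c) fails, then there is a non-zero complex matrix $(\kappa_{bc})$ such that:
\[
\sum_{b,c}\kappa_{bc}\,(\phi^b)\tp\psi^c=0,\qquad \sum_{b,c}\kappa_{bc}\,(\phi^b)\tp\partial_jH(z)\,\psi^c=0\quad\text{for all }j.
\]
Apply $\delta_x$ to $(H(z)-\lambda)\psi^c=0$ and multiply by $(\phi^b)\tp$. We obtain:
\[
\phi^b(x)\psi^c(x)=\delta_x\lambda\;(\phi^b)\tp\psi^c-\sum_j\frac{\delta_xz_j}{z_j}\,(\phi^b)\tp\partial_jH(z)\,\psi^c.
\]
Thus $\sum\kappa_{bc}\phi^b(x)\psi^c(x)=0$ for all $x$. By \eqref{eq:dT} and Theorem \ref{t:jets}, the form $\Lambda(M)=\sum\kappa_{bc}(\phi^b_S)\tp M(z)\psi^c_S$ vanishes on $\cM(\cK)$.

Since $z\ne z^{-1}$, there is a Laurent polynomial $g$ with $g(z)=1$ and $g(z^{-1})=0$. Let $M_1$ be any bilinear form on $\bC^S/\cK$. Then $M(\zeta)=g(\zeta)M_1+g(\zeta^{-1})M_1\tp$ belongs to $\cM(\cK)$, and $M(z)=M_1$. The $\psi^c_S$ are linearly independent modulo $\cK$, and so are the $\phi^b_S$. It follows that all the $\kappa_{bc}$ vanish, a contradiction.

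It remains to prove the last assertion of the theorem. At a multiple eigenvalue $\lambda$, part (c) gives a real direction in which the compression of the derivative of $H(e^{ik})$ is non-zero. By Rellich's theorem, along this line some analytic eigenvalue passes through $\lambda$ with non-zero derivative, so $\lambda$ is interior to the spectrum. A spectral edge is therefore a simple eigenvalue wherever it is attained. There it is a local extremum of a band function, and (a) and (b) apply. This ends our proof. \fin

\begin{remark}\label{r:complex}
The proofs of (a) and (b) do not use that $|z_j|=1$. For generic $V$ these statements thus hold for all simple critical points of the complex Bloch variety, which are the subject of \cite{DKS} and \cite{FS1}.
\end{remark}

\subsection{Some consequences}\label{ss:cons}
Theorem \ref{t:main}(c) shows that the codimension count of von Neumann and Wigner \cite{NW} is correct in our setting. For families of Hermitian matrices which may be perturbed freely, the generic occurrence of conical points was studied by Drouot \cite{Dr}.

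\begin{corollary}\label{c:cross}
Let $\Gamma$ and $V$ be as in Theorem \ref{t:main}. Every eigenvalue of $H(e^{ik})$ has multiplicity at most $\sqrt{d+1}$. In particular:
\begin{enumerate}
\item[(a)] If $d=2$, then all band functions are simple, and they are real analytic Morse functions on the whole torus.
\item[(b)] If $d=3$, then there are finitely many crossings, and each of them is a conical double point.
\end{enumerate}
\end{corollary}

\begin{proof}
The Hermitian matrices of size $m$ form a real vector space of dimension $m^2$, so $m^2\le d+1$. This gives (a). If $d=3$ and there is a crossing at $k_0$, then $m=2$ and the traceless parts of the three compressions form a basis of the traceless Hermitian matrices. By first order perturbation theory, the difference of the two bands is $\sqrt{q(k-k_0)}+O(|k-k_0|^2)$ for a positive definite quadratic form $q$. So the crossings are conical and isolated.
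\end{proof}

The next statement is immediate, since $\sys(\nu\Gamma_0)\ge\nu$.

\begin{corollary}\label{c:perturb}
Let $H_0$ be an operator on $G$ whose weights and potential are periodic for some lattice $\Gamma_0$. For every integer $\nu\ge L(G)$ there are arbitrarily small $\nu\Gamma_0$-periodic potentials $V$ such that all the spectral edges of $H_0+V$ are regular. \fin
\end{corollary}

\subsection{An example}
The following variant of the counterexamples of \cite{FK1, FK2} shows the role of short vectors.

\begin{example}\label{e:index}
Let $G=\bZ^2$ with unit weights, and let $\Gamma=\{x\mid x_1+x_2\in q\bZ\}$ for $q\ge2$. Its index is $q$, whereas $\sys\Gamma=\sqrt2$. A potential is a $q$-periodic sequence $V_l$, where $l=x_1+x_2$. On the Bloch functions $e^{i\theta\cdot x}u(l)$ the operator acts by:
\[
u(l)\mapsto b\,u(l+1)+\bar b\,u(l-1)+V_l\,u(l),\qquad b=e^{i\theta_1}+e^{i\theta_2}.
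\]
Assume that $V_0>V_l+4$ for $0<l<q$, which is an open condition. Since $\|A\|\le4$, all band functions but the highest stay below $V_0$. The highest one is at least the diagonal entry $V_0$, and it equals $V_0$ when $b=0$. So $V_0$ is a spectral edge, and it is attained along the curve $\theta_1-\theta_2=\pi$.
\end{example}

\section{Families of potentials and isolated critical points}\label{s:families}

Degenerate critical points are to be expected in one-parameter families of potentials. Curves of critical points are much rarer, as the higher jets in Theorem \ref{t:jets} show. Recall that $H$ has a \emph{flat band} if some $\lambda$ is an eigenvalue of $H(e^{ik})$ for all $k$.

\begin{theorem}\label{t:family}
Let $d\ge2$, $s\ge0$ and $\sys\Gamma\ge L(G,s+d+1)$. Let $\mathcal B$ be the set of potentials without flat bands for which some band function has a non-isolated critical point in the set where it is simple. Then $\mathcal B$ has codimension greater than $s$ in $\bR^{X/\Gamma}$.
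\end{theorem}

\begin{proof}
The set $\mathcal B$ is semi-algebraic. If the statement were false, then $\mathcal B$ would contain an $s$-generic potential $V$. Let $S_0$ be a set of at most $s$ elements of $X/\Gamma$ outside which the values of $V$ are algebraically independent, and let $\delta_x$, $x\notin S_0$, be the associated derivations of $\bC$.

The critical set is semi-algebraic and infinite. It therefore contains a real analytic arc $z(t)=e^{ik(t)}$ of simple critical points such that $k'(0)\ne0$ and $z(0)^2\ne1$. The eigenvalue $\lambda$ is constant along this arc. Applying \eqref{eq:chain} at each of its points, we get, for $x\notin S_0$:
\[
\rho_x(z(t))=\delta_x\lambda-\sum_{y\in S_0}\delta_xV(y)\,\rho_y(z(t)).
\]
So the functions $t\mapsto\rho_x(z(t))$, for all $x$, span a space of dimension at most $s+1$. Hence they are all killed by some functional $\mathcal D=\sum_{l=0}^{\nu}\beta_l\frac{d^l}{dt^l}|_{t=0}$ with $\nu\le s+1$ and $\beta_\nu\ne0$.

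We apply Theorem \ref{t:jets} with $r=s+d+1$, $Z=\{z(0)^{\pm1}\}$, $W=V-\lambda$, and $S$ given by Remark \ref{r:generic}(2). Formula \eqref{eq:rho} now holds without an error term, so the form
\[
\Lambda(M)=\mathcal D\big(\phi_S(t)\tp M(z(t))\psi_S(t)\big)
\]
vanishes on $\cM(\cK)$. By \eqref{eq:periodize}, an eigenfunction supported in $D$ would give a flat band. So Remark \ref{r:K} provides $M_0$ as in \eqref{eq:M0}. As in \eqref{eq:g}, there is a Laurent polynomial $g$ with $g(\zeta^{-1})=g(\zeta)$ such that $g(z(t))$ has a simple zero at $t=0$. Then $\Lambda(g^\nu M_0)\ne0$, a contradiction.
\end{proof}

\begin{remark}
The proof only needs that $H$ has no finitely supported eigenfunction. This is always true on the graph $\bZ^d$: if $x$ is a point of the support with maximal first coordinate, then the equation fails at $x+(1,0,\ldots,0)$. For $G=\bZ^d$ the words ``without flat bands'' may therefore be dropped from Theorem \ref{t:family}.
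\end{remark}

\end{document}
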